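\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{csq}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\nv}{\nabla_{\mathbb V}}
\newcommand{\nh}{\nabla_{\mathbb H}}
\newcommand{\nhs}{\nabla_{\mathbb H^{\Omega}}}
\newcommand{\nt}{\nabla^{\Omega}_t}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Magnetic flows of nonpositive curvature]{Tensor tomography and ergodicity for magnetic flows of nonpositive curvature}
\author{Claude}
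\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D40, 37D25, 53C65}
\keywords{Magnetic flows, Pestov identity, Tensor tomography, Liv\v{s}ic theorem, Ergodicity}

\begin{document}

\begin{abstract}
We study tensor tomography for magnetic flows of nonpositive magnetic curvature on closed manifolds of any dimension. The flow need not be Anosov and the magnetic form need not be closed. First, when the curvature degenerates only to finite order, we prove a smooth Liv\v{s}ic theorem and the solenoidal injectivity of the magnetic ray transform in every degree. Second, for arbitrary degeneracy, we determine the $L^2$ solutions of the transport equation with polynomial right-hand side. An extra regularity assumption is needed only at the lowest energy, and it is optimal on surfaces. In particular, every nonzero magnetic field of nonpositive curvature has an ergodic flow.

The proofs rest on a virial theorem, which makes Pestov identities available for rough functions.
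\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

This article deals with tensor tomography for magnetic flows that need not be uniformly hyperbolic. Throughout, $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$, and $\Omega$ is a smooth $2$-form, not necessarily closed. The same letter stands for the Lorentz force, so that $\Omega(a,b)=\ip{\Omega a}{b}$. The unit speed solutions of $\nabla_{\gamma'}\gamma'=\Omega\gamma'$ define the magnetic flow $\varphi_t$ on $SM$. It preserves the Liouville measure, and we write $F$ for its generator.

The \emph{magnetic ray transform} $I^\Omega f$ of $f\in C^\infty(SM)$ is the collection of the integrals of $f$ over the closed orbits. Let $f=\sum_k f_k$ be the expansion in fiberwise spherical harmonics. We say that $f$ has \emph{degree $\le m$} if $f_k=0$ for $k>m$. The transform is \emph{solenoidal injective in degree $\le m$} if every such $f$ with $I^\Omega f=0$ is of the form $Fu$, with $u$ smooth of degree $\le\max(m-1,0)$.

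\subsection{Magnetic curvature}

The tangential magnetic sectional curvature \cite{Ass24,Bea26} is an endomorphism $\M_v$ of $v^\perp$, whose quadratic form is
\begin{equation}\label{eq:M}
\ip{\M_v z}{z}=\ip{\mathcal R(z,v)v}{z}-\ip{(\nabla_z\Omega)v}{z}+\tfrac34\ip{\Omega v}{z}^2+\tfrac14|\Omega z|^2 .
\end{equation}
We write $\M\le0$ if this form is nonpositive for all $v\in SM$. Normal fields along a magnetic geodesic are differentiated by the metric connection $\nt Z=(\nabla_{\gamma'}Z-\frac12\Omega Z)^\perp$. For $T>0$ and $x\in M$, let
\[
\kappa_T(x)=\min\Big(-\int_0^T\ip{\M Z}{Z}\,dt\Big).
\]
The minimum runs over the magnetic geodesics issued from $x$ and the unit normal fields $Z$ along them with $\nt Z=0$. It is a fiberwise minimum of a smooth function on a compact bundle, so $\kappa_T$ is Lipschitz.

\begin{df}
A system with $\M\le0$ has \emph{finite type} if $\kappa_T^{-\alpha}\in L^1(M)$ for some $T,\alpha>0$.
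\end{df}

This holds in the following cases.
\begin{itemize}
\item There is a function $\kappa\ge0$ on $M$ with $\ip{\M z}{z}\le-\kappa|z|^2$ and $\kappa^{-\alpha}\in L^1(M)$. Indeed, the largest such $\kappa$ is Lipschitz, whence $\kappa_T\ge C^{-1}\kappa^2$.
\item The system is real analytic, $\M\le0$, and the magnetic geodesics carrying a parallel unit normal field with $\ip{\M Z}{Z}\equiv0$ do not cover an open set. Here $\kappa_T$ is subanalytic and \L ojasiewicz's inequality applies.
\end{itemize}
Such flows need not be Anosov. For an example, take a surface whose curvature is negative except along one closed geodesic, where it vanishes to finite order. Then add a small magnetic field supported away from that geodesic.

\subsection{Tensor tomography}

Solenoidal injectivity is known in the following cases, all of which concern Anosov flows.
\begin{itemize}
\item For $\Omega=0$ and nonpositive curvature, in every degree \cite{CS98}; see also \cite{PSU15}.
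\item For closed $\Omega$, when $m\le1$ \cite{DP08}, when $n=m=2$ \cite{Ain15}, and when $m=2$ under a curvature condition \cite{MTR25}.
\item In degree $\le m$, by Beaufort \cite[Theorem 1.1]{Bea26}, if for some constant $\kappa>0$
\[
\ip{\M z}{z}+\Big(\frac{m(m-1)}{2m+n-2}+(n-2)\frac{m-1}{m}\Big)\ip{\Omega v}{z}^2\le-\kappa|z|^2 .
\]
For a given $\Omega\ne0$, this holds for only finitely many $m$.
\end{itemize}

Our first result removes the term depending on $m$, and it allows the curvature to vanish along entire orbits. By a \emph{measurable solution} of $Fu=f$ we mean a measurable function $u$ such that, for each $t$, one has $u\circ\varphi_t-u=\int_0^tf\circ\varphi_{t'}\,dt'$ almost everywhere.

\begin{thm}\label{thm:A}
Assume that $\M\le0$ and that the system has finite type.
\begin{itemize}
\item[(1)] If $f\in C^\infty(SM)$ and $I^\Omega f=0$, then $f=Fu$ for some $u\in C^\infty(SM)$. Moreover, every measurable solution of $Fu=f$ with $f$ smooth agrees almost everywhere with a smooth function.
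\item[(2)] The transform $I^\Omega$ is solenoidal injective in every degree.
\end{itemize}
\end{thm}

\subsection{Rough solutions and ergodicity}

Our second result puts no restriction on the set where the curvature vanishes. It applies to flows with flat strips, and to flows with no closed orbit at all.

\begin{thm}\label{thm:B}
Assume that, for some constant $c\ge0$,
\begin{equation}\label{eq:hyp}
\ip{\M_vz}{z}+c\ip{\Omega v}{z}^2\le0,\qquad\forall v\in SM,\ \forall z\perp v .
\end{equation}
Let $u\in L^2(SM)$ be such that $Fu$ is smooth of degree $\le m$. If $c=0$ and $m\ge2$, assume in addition that
\begin{equation}\label{eq:extra}
\sum_k k^{2m+n-4}\|u_k\|^2<\infty .
\end{equation}
Then $u=u'+u''$, where $u'$ is smooth of degree $\le\max(m-1,0)$, and $u''$ is a first integral whose spherical harmonics are parallel tensors. Moreover $u''=0$, unless $\Omega=0$ and $(M,g)$ has rank at least two.
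\end{thm}

If $\Omega$ satisfies $\M\le0$, then $t\Omega$ satisfies \eqref{eq:hyp} with some $c>0$ for all $0\le t<1$ (Lemma \ref{lem:energy}). Thus \eqref{eq:extra} concerns only the lowest energy at which the curvature is nonpositive. It cannot be dropped, and its exponent is optimal for $n=2$ (Appendix \ref{app}). Taking $m=0$ gives the following.

\begin{csq}\label{cor:erg}
If $\M\le0$, the magnetic flow is ergodic for the Liouville measure, unless $\Omega=0$ and $(M,g)$ has rank at least two.
\end{csq}

We do not claim the case $\Omega=0$ of Corollary \ref{cor:erg} as new. It is due to Rodriguez Hertz, Rodriguez Hertz and Wu for surfaces \cite{RRW26}, and to Liu and Liu for analytic metrics \cite{LL26}. The smooth case in all dimensions has been announced; see \cite[Section 4]{Ver26}. For magnetic surfaces of constant intensity, transitivity was proved in \cite{HW26}.

The proofs have two ingredients. The first is a virial theorem for $L^2$ functions. Regularizing a conjugate operator by an arctangent and bounding a third commutator is an idea of Merkli and Fr\"ohlich \cite{Mer01,FM04}. We add a rescaling that makes this commutator bounded in our setting.

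The second ingredient is a Pestov inequality with vector-valued weights on the spherical harmonics. Scalar weights go back to \cite{GK80,PSU15,PS18}. Comparing the energies of successive modes of a rough first integral is also the strategy of the recent work on triangular billiards \cite{Ope26}, which builds on work of Forni and Moll.

\subsection{Perspectives}

We do not determine the kernel of $I^\Omega$ for all systems with $\M\le0$. Some further assumption is needed, since horocycle flows have no closed orbits, and since measurable solutions can be singular when there is a flat cylinder. We also leave open the case of Anosov flows with curvature of both signs, and the best exponent in \eqref{eq:extra} for $n\ge3$.

\subsection{Organization of the paper}

Section \ref{sec:geo} collects the geometric identities. Section \ref{sec:virial} proves the virial theorem and an energy estimate for rough solutions. Theorem \ref{thm:B} is proved in Section \ref{sec:freq} and Theorem \ref{thm:A} in Section \ref{sec:livsic}. Appendix \ref{app} contains two examples.

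\section{Magnetic geometry}\label{sec:geo}

\subsection{Structural equations}

All volumes are normalized to be $1$, and $\|\cdot\|$ is the $L^2$ norm. Let $X$ be the geodesic vector field. Let $\nv$ and $\nh$ be the vertical and horizontal gradients, with values in the bundle $\mathcal N\to SM$ with fiber $v^\perp$. Then $F=X+Y$, where $Yu=\ip{\Omega v}{\nv u}$. We set
\[
\Omega^0z=\tfrac12(\Omega z)^\perp,\qquad \nhs=\nh-\Omega^0\nv .
\]
The derivative $\nt$ along orbits defines a skew-adjoint operator $\mathbb F$ on sections of $\mathcal N$.

\begin{pps}[{\cite[Proposition 4.1, Theorem 4.9, Appendix A]{Bea26}}]
For $u\in C^\infty(SM)$,
\begin{gather}
\mathbb F\nv u-\nv Fu=-\nhs u,\qquad
\mathbb F\nhs u-\nhs Fu=\M^T\nv u-(Fu)\,\Omega v,\label{eq:struct}\\
\|\nv Fu\|^2-(n-1)\|Fu\|^2=\|\mathbb F\nv u\|^2-\Rea\ip{\M\nv u}{\nv u}.\label{eq:pestov}
\end{gather}
On $TSM/\R F\cong\mathcal N\oplus\mathcal N$, the orbits of $d\varphi_t$ are the pairs $(J,\nt J)$ with $(\nt)^2J+\M J=0$.
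\end{pps}

\subsection{Spherical harmonics}

Put $\nu=\frac{n-2}2$, $\ell_k=k+\nu$ and $\lambda_k=k(k+n-2)=\ell_k^2-\nu^2$. The space $\mathcal H^k$ of spherical harmonics of degree $k$ is the $\lambda_k$-eigenspace of $\nv^*\nv$. We have $X=X_++X_-$ with $X_\pm:\mathcal H^k\to\mathcal H^{k\pm1}$, and $X_+$ has injective symbol \cite{GK80}. The operator $Y$ preserves $\mathcal H^k$, and its norm there is $O(k)$.

The Riemannian identity $(\nv^*\nh u)_k=(k+n-2)X_+u_{k-1}-kX_-u_{k+1}$ (see \cite{PSU15}) and the identity $\nv^*\Omega^0\nv=-\nu Y$ \cite[Lemma 5.2]{Bea26} give
\begin{equation}\label{eq:div}
(\nv^*\nhs u)_k=\nu\,(Fu)_k-\ell_k\,(X_-u_{k+1}-X_+u_{k-1}).
\end{equation}
We will also use that $\sum_{k\ge1}\lambda_k^{-1}\|(\nv^*Z)_k\|^2\le\|Z\|^2$ for every $L^2$ section $Z$ of $\mathcal N$.

\subsection{Nonpositive curvature}

From now on we assume $\M\le0$.

\begin{lem}\label{lem:energy}
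For orthonormal $v,z$, we have $\sec(v,z)+\frac14|\Omega z|^2\le0$. For $0\le t<1$, the form $t\Omega$ satisfies \eqref{eq:hyp} with some $c>0$.
\end{lem}

\begin{proof}
Write \eqref{eq:M} as $\sec-l+q$, where $l$ is linear and $q$ is quadratic in $\Omega$. Note that $q\ge\ip{\Omega v}{z}^2$. Averaging over $\pm v$ gives $\sec+q\le0$, hence the first claim. The second follows from
\[
\sec-tl+t^2q=t(\sec-l+q)+(1-t)(\sec+q)-(1-t^2)q.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:index}
Every normal field $Z$ along a magnetic geodesic issued from $x$ satisfies
\[
\int_0^T\big(|\nt Z|^2-\ip{\M Z}{Z}\big)\,dt\ge C_T^{-1}\kappa_T(x)\,|Z(0)|^2 .
\]
\end{lem}

\begin{proof}
Let $Z_0$ be parallel with $Z_0(0)=Z(0)$. Then $\int_0^T|Z-Z_0|^2\le T^2\int_0^T|\nt Z|^2$. Apply the triangle inequality for the nonnegative form $-\int_0^T\ip{\M\cdot}{\cdot}$ to $Z_0=Z-(Z-Z_0)$.
\end{proof}

\section{Energy estimates for rough solutions}\label{sec:virial}

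\subsection{Symbol calculus}

Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta$ is the Laplacian of $SM$, and let $\|w\|_r=\|\Lambda^rw\|$. For $\zeta\in T^*SM$, let $i\tau$, $i\eta$ and $i\xi$ be the principal symbols of $F$, $\nv$ and $\nhs$. Then $(\tau,\eta,\xi)$ are linear coordinates on each fiber of $T^*SM$. Let $\Phi_t$ be the cotangent lift of $\varphi_t$. For a symbol $a$, we write $\dot a$ for its derivative along $\Phi_t$.

We identify functions with half-densities and fix a Weyl quantization $\Op$, so that real symbols give symmetric operators. The Weyl symbol of an operator is well defined up to terms two orders lower, and that of $F$ is $i\tau$. We use the following facts from \cite[Chapter XVIII]{Hor85}. For $a\in S^k$ and $b\in S^l$,
\begin{equation}\label{eq:calc}
\begin{gathered}
[F,\Op(a)]-\Op(\dot a)\in\Psi^{k-2},\qquad
\Op(b)\Op(a)\Op(b)-\Op(ab^2)\in\Psi^{k+2l-2},\\
\Op(a)\Op(b)+\Op(b)\Op(a)-2\Op(ab)\in\Psi^{k+l-2}.
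\end{gathered}
\end{equation}
The \emph{Fefferman--Phong inequality} states that $\Op(a)\ge-C$ if $0\le a\in S^2$. In all these statements the bounds depend on finitely many seminorms.

We also use the classes $S(\varpi)$ and $\Psi(\varpi)$ for weights $\varpi=\langle\zeta\rangle^{k}(1+\langle\zeta\rangle/N)^{l}$, with $N\ge1$. They are defined by $|\partial_x^{\mathbf a}\partial_\zeta^{\mathbf b}a|\le C_{\mathbf a\mathbf b}\,\varpi\,\langle\zeta\rangle^{-|\mathbf b|}$, with constants independent of $N$. These weights are temperate uniformly in $N$, so \eqref{eq:calc} holds uniformly in these classes. The operator $\Lambda^k(1+\Lambda/N)^l$ is uniformly elliptic in $\Psi(\varpi)$ \cite[Chapter XII]{Tay81}.

\subsection{A virial theorem}

Let $V\in C^\infty(SM,\R)$ and $P=F-iV$. This operator is skew-adjoint on its maximal domain.

\begin{pps}\label{pps:virial}
Let $\gamma\in S^1$ be real with $\gamma\ge C^{-1}\langle\zeta\rangle$. Let $D=\Op(\dot\gamma)$, let $Q\in\Psi^0$ be self-adjoint, and set
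\[
R=[P,D]-\tfrac1{2i}(PQ+QP)\in\Psi^1 .
\]
There are operators $K_h:L^2\to H^{1/2}$, converging strongly to the identity on $L^2$ as $h\to0$, with the following property. If $w\in L^2$ and $f=Pw$ is smooth, then
\begin{equation}\label{eq:virial}
\lim_{h\to0}\ip{RK_hw}{K_hw}=-2\Rea\ip{Df}{w}-\Ima\ip{Qf}{w}.
\end{equation}
\end{pps}

\begin{proof}
For an operator $B$, write $\dot B=[P,B]$. The notation $O(\cdot)$ refers to the operator norm on $L^2$, uniformly in $0<h\le1$.

\emph{Step 1: rescaling.} Put
\[
s_h=(1+h^2\gamma)^{-1/2},\qquad S=\Op(s_h),\qquad A=hSDS .
\]
The family $S$ is bounded in $\Psi^0$, and $hS$ is bounded in $\Psi^{-1/2}$. Hence $A$ and $\dot A$ are bounded in $\Psi^{1/2}$, while $h^{-1}\dot A$ is bounded in $\Psi^1$. For fixed $h$, both $A$ and $\dot A$ are self-adjoint of order $0$. A commutator with $A$ lowers the order by $\frac12$, so
\begin{equation}\label{eq:third}
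[A,\dot A]=O(1),\qquad [A,[A,\dot A]]=O(h).
\end{equation}
The family $\dot S$ is bounded in $\Psi^0$, with principal symbol $-\frac12h^2\dot\gamma s_h^3$. Thus $\dot SDS+SD\dot S$ and $-A^2$ are bounded families in $\Psi^1$ with the same principal symbol $-h^2\dot\gamma^2s_h^4$. This gives
\begin{equation}\label{eq:riccati}
h^{-1}\dot A=S\dot DS-A^2+O(1).
\end{equation}

\emph{Step 2: functions of $A$.} Let $b=(1+A^2)^{-1/2}$ and $b'=-A(1+A^2)^{-3/2}$. Both are integrals of $e^{itA}$ against exponentially decaying integrable functions of $t$. Therefore $\|[b,B]\|+\|[b',B]\|\le C\|[A,B]\|$ for every bounded $B$. Duhamel's formula reads
\[
[P,e^{itA}]=i\Big(\int_0^te^{it'A}\dot Ae^{-it'A}\,dt'\Big)e^{itA}.
\]
By \eqref{eq:third}, the rectangle rule and the trapezoid rule give
\[
[P,e^{itA}]=it\dot Ae^{itA}+O(t^2)=\tfrac{it}2\big(\dot Ae^{itA}+e^{itA}\dot A\big)+O(h|t|^3).
\]
The first expansion shows that $\dot b=\dot Ab'+O(1)=b'\dot A+O(1)$. We insert the second in $\arctan A=\int_0^\infty e^{-t}t^{-1}\sin(tA)\,dt$ and obtain
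\[
[P,\arctan A]=\tfrac12(\dot Ab^2+b^2\dot A)+O(h)=b\dot Ab+\tfrac12[b,[b,\dot A]]+O(h)=b\dot Ab+O(h).
\]
Define $K=K_h=Sb$. Since $0\le bA^2b\le1$, \eqref{eq:riccati} yields
\begin{equation}\label{eq:first}
h^{-1}[P,\arctan A]=K^*\dot DK+O(1).
\end{equation}

Next, let $Q'=SQS$ and $B=Q'\dot A$. The family $B$ is bounded in $\Psi^{1/2}$, so $[A,B]=O(1)$. Also $\dot AQ'=B+O(1)$. As $\dot K=S\dot b+O(1)$, we get
\begin{equation}\label{eq:second}
K^*Q\dot K-\dot K^*QK=bQ'\dot b-\dot bQ'b+O(1)=bBb'-b'Bb+O(1)=O(1).
\end{equation}

\emph{Step 3: the limit.} Let $w\in L^2$ be such that $f=Pw$ is smooth. We pair \eqref{eq:first} with $w$, and use $PKw=Kf+\dot Kw$ together with \eqref{eq:second}. This gives
\begin{equation}\label{eq:third2}
\ip{RKw}{Kw}=-2\Rea\ip{h^{-1}(\arctan A)f}{w}-\Ima\ip{QKf}{Kw}+\ip{Z_hw}{w},
\end{equation}
where $Z_h=O(1)$ does not depend on $w$.

If $\psi$ is smooth, then $S\psi\to\psi$ and $h^{-1}A\psi\to D\psi$ in $C^\infty$, and
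\[
\|(b-1)\psi\|+\|(\arctan A-A)\psi\|\le2\|A^2\psi\|\le C_\psi h^2 .
\]
Moreover $S:L^2\to H^{1/2}$ has norm at most $C/h$. Hence $K\psi\to\psi$ in $H^{1/2}$, and $h^{-1}(\arctan A)\psi\to D\psi$ in $L^2$. In particular $K\to1$ strongly on $L^2$. The first two terms on the right of \eqref{eq:third2} therefore converge to the right side of \eqref{eq:virial}.

When $w$ is smooth, the left side of \eqref{eq:third2} tends to $\ip{Rw}{w}$, which equals the right side of \eqref{eq:virial}. So $\ip{Z_hw}{w}\to0$ for smooth $w$. Since $Z_h=O(1)$, the same holds for every $w\in L^2$.
\end{proof}

\subsection{A convex norm}

Fix $T>0$. By \eqref{eq:struct}, along an orbit of $\Phi_t$ the function $\tau$ is constant, and
\begin{equation}\label{eq:dual}
\nt\eta=-\xi,\qquad\nt\xi=\M^T\eta-\tau\,\Omega v .
\end{equation}
We define three functions on $T^*SM$:
\begin{gather*}
\rho^2=1+\tau^2+\int_0^T|\eta|^2\circ\Phi_t\,dt,\qquad
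e=\tau^2+\int_0^T\big(|\xi|^2-\ip{\M\eta}{\eta}\big)\circ\Phi_t\,dt,\\
y=-\tau+\int_0^T\ip{\Omega v}{\eta}\circ\Phi_t\,dt .
\end{gather*}
The quadratic form $\rho^2-1$ is positive definite, because $\xi=0$ when $\eta$ vanishes on an interval. So $\rho$ is an elliptic symbol of order $1$. By \eqref{eq:dual} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:convex}
\rho\ddot\rho=e-\dot\rho^2+\tau y,\qquad\dot\rho^2\le e .
\end{equation}

Let $U_t\psi=\psi\circ\varphi_{-t}$. Let $E$ be the real symmetric differential operator with quadratic form
\[
\E(\psi)=\int_{SM}e(d\psi)=\|F\psi\|^2+\int_0^T\Big(\|\nhs U_t\psi\|^2-\Rea\ip{\M\nv U_t\psi}{\nv U_t\psi}\Big)dt .
\]
Its Weyl symbol is $e$ modulo $S^0$. We extend $\E$ to $L^2$ as the closure of this nonnegative form, with value $+\infty$ outside the form domain. It is then lower semicontinuous on $L^2$.

\subsection{The energy estimate}

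\begin{pps}\label{pps:energy}
Fix $\sigma\ge0$ and $\beta>0$. For $N\ge1$, let
\[
L_N=\Lambda^{(\sigma-1)/2}(1+\Lambda/N)^{-\sigma/2}.
\]
Let $G=\Lambda^{-\beta/2}$; if $\sigma>0$, one may also take $G=(1+\Lambda/N)^{-1/2}$. There are $C$ and $r$, independent of $N$ and $V$, such that every $w\in L^2$ with $f=(F-iV)w$ smooth satisfies
\[
\E(GL_Nw)\le C\big(\|L_Nw\|^2+N^\sigma\|V\|_{C^r}\|w\|^2+\|f\|_r^2\big).
\]
\end{pps}

\begin{proof}
Let $\omega(\rho)=(2-\rho^{-\beta})\rho^\sigma(1+\rho/N)^{-\sigma}$ and $\varpi=\omega/\rho$. Then $\omega\le2N^\sigma$, and $L_N$ is uniformly elliptic in $\Psi(\varpi^{1/2})$. For fixed $N$, Proposition \ref{pps:virial} applies to
\[
\gamma=1+\int_1^\rho\omega,\qquad Q=\Op(\varpi y).
\]
By \eqref{eq:convex},
\[
a:=\ddot\gamma-\tau\varpi y=\omega'\dot\rho^2+\varpi(e-\dot\rho^2)\ge\min(\omega',\varpi)\,e
\ge C^{-1}\varpi\Big(\rho^{-\beta}+\frac{\sigma}{1+\rho/N}\Big)e .
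\]
We have $a\in S(\varpi\rho^2)$, $D\in\Psi(\varpi\rho^2)$ and $Q\in\Psi(\varpi\rho)$. So \eqref{eq:calc} gives $R=\Op(a)+R_1+R_2$, where $R_1\in\Psi(\varpi)$ and
\[
R_2=-i[V,D]+\tfrac12(VQ+QV),\qquad\|R_2\|_{L^2\to L^2}\le CN^\sigma\|V\|_{C^r}.
\]

Let $l$ and $g_0$ be real Weyl symbols of $L_N^{-1}$ and $G$. Modulo a bounded family in $\Psi^0$,
\[
L_N^{-1}(\Op(a)+R_1)L_N^{-1}-\varepsilon\,GEG=\Op(l^2a-\varepsilon g_0^2e).
\]
The last symbol is bounded in $S^2$. By the lower bound on $a$, it is nonnegative for $|\zeta|\ge C$ if $\varepsilon>0$ is small, uniformly in $N$. The Fefferman--Phong inequality now gives
\[
\varepsilon\,\E(GL_N\psi)\le\ip{R\psi}{\psi}+C\|L_N\psi\|^2+CN^\sigma\|V\|_{C^r}\|\psi\|^2 .
\]
This holds for smooth $\psi$. For fixed $N$ the operator $L_N$ has order $-\frac12$, so it extends to $\psi\in H^{1/2}$.

Take $\psi=K_hw$ and let $h\to0$. The families $L_N^{-1}D$ and $L_N^{-1}Q$ are bounded in $\Psi^{(\sigma+3)/2}$. Hence the limit \eqref{eq:virial} is at most $C\|f\|_r\|L_Nw\|$. The result follows by lower semicontinuity of $\E$.
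\end{proof}

\begin{csq}\label{cor:reg}
If $u\in L^2$ and $Fu$ is smooth, then $\nhs u\in L^2$, and $u_k\in H^1$ for every $k$.
\end{csq}

\begin{proof}
Take $\sigma=1$, $V=0$ and $G=(1+\Lambda/N)^{-1/2}$. Then $\E((1+\Lambda/N)^{-1}u)$ is bounded as $N\to\infty$, so $\E(u)<\infty$. Hence $\nhs U_tu\in L^2$ for some $t$. Since $U_tu-u$ is smooth, $\nhs u\in L^2$.

The horizontal lift $Z^H$ of a vector field on $M$ commutes with the projection on $\mathcal H^k$. Moreover, $Z^Hu$ is a smooth combination of $Fu$, $\nhs u$ and vertical derivatives of $u$. The projection of each of these terms on $\mathcal H^k$ lies in $L^2$. So $u_k\in H^1$.
\end{proof}

\section{Frequency localization}\label{sec:freq}

In this section functions are real-valued and \eqref{eq:hyp} holds.

\subsection{A localized Pestov inequality}

Set $a_0=n-1$, $b_0=0$ and, for $k\ge1$,
\[
a_k=2\ell_k\frac{k+n-1}{k+n-2},\qquad b_k=2\ell_k\frac{k-1}{k}.
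\]
For $k\ge1$ we have $a_k-b_k=4\ell_k^2/\lambda_k\ge4$ and $a_k+b_k\le4\ell_k$. Consequently
\begin{equation}\label{eq:ab}
(\ell_k-1)a_k\ge(\ell_k+1)b_k .
\end{equation}

\begin{lem}\label{lem:beurling}
Let $w\in H^1$ have finite degree and take values in a Euclidean space. Then $\sum_kI_k\le0$, where
\[
I_k=a_k\big\|X_-w_{k+1}+\tfrac12Yw_k\big\|^2-b_k\big\|X_+w_{k-1}+\tfrac12Yw_k\big\|^2+c\|Yw_k\|^2 .
\]
\end{lem}

\begin{proof}
By density, and by summing over the components, we may take $w$ smooth and scalar. Let $f=Fw$ and $d_k=X_-w_{k+1}-X_+w_{k-1}$. By \eqref{eq:struct} and \eqref{eq:div},
\[
(\nv^*\mathbb F\nv w)_k=(\lambda_k-\nu)f_k+\ell_kd_k .
\]
So \eqref{eq:pestov} and \eqref{eq:hyp} give
\[
(n-1)\|f_0\|^2+\sum_{k\ge1}\Big(\lambda_k^{-1}\|(\lambda_k-\nu)f_k+\ell_kd_k\|^2-(\lambda_k-n+1)\|f_k\|^2\Big)+c\|Yw\|^2\le0 .
\]
Since $(\lambda_k-\nu)^2-\lambda_k(\lambda_k-n+1)=\ell_k^2$, the $k$-th term of the sum equals
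\[
\tfrac14a_k\|f_k+d_k\|^2-\tfrac14b_k\|f_k-d_k\|^2 .
\]
Finally $f_k+d_k=2X_-w_{k+1}+Yw_k$ and $f_k-d_k=2X_+w_{k-1}+Yw_k$.
\end{proof}

\subsection{Vector-valued weights}

Let $m\ge1$, and let $u\in L^2$ be such that $Fu$ is smooth of degree $\le m$. By Corollary \ref{cor:reg}, the functions
\[
p_k=X_+u_{k-1},\qquad q_k=Yu_k,\qquad r_k=X_-u_{k+1},\qquad d_k=r_k-p_k
\]
lie in $L^2$. They satisfy $p_k+q_k+r_k=0$ for $k>m$. By the same corollary and \eqref{eq:div},
\begin{equation}\label{eq:apriori}
\sum_{k\ge1}\big(\|d_k\|^2+k^{-2}\|q_k\|^2\big)<\infty .
\end{equation}

Fix $0\le s<\ell_m$. For $k\ge m$, put
\[
\epsilon_k=\frac s{\ell_k},\qquad
\theta_k=1-(1+\epsilon_{k+1})(1-\epsilon_k)=\frac{s(s+1)}{\ell_k(\ell_k+1)},\qquad
\frac{\mu_{k+1}}{\mu_k}=\frac{1+\epsilon_{k+1}}{1-\epsilon_k},
\]
with $\mu_m=1$. The sequence $\mu_k$ is nondecreasing and comparable to $k^{2s}$. Since $\theta_k\ge0$, we can choose inductively vectors $\mathbf t_k$ in a Hilbert space such that
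\[
|\mathbf t_k|^2=\mu_k,\qquad\ip{\mathbf t_k}{\mathbf t_{k+1}}=(1+\epsilon_{k+1})\mu_k=(1-\epsilon_k)\mu_{k+1}.
\]
The orthogonal projection of $\mathbf t_k$ on $\mathbf t_{k+1}$ is $(1-\epsilon_k)\mathbf t_{k+1}$, and the remainder has squared length $\theta_k\mu_k$. For $k>m$, its projection on $\mathbf t_{k-1}$ is $(1+\epsilon_k)\mathbf t_{k-1}$, and the remainder has squared length $\theta_{k-1}\mu_k$.

We apply Lemma \ref{lem:beurling} to $w=\sum_{k\ge m}\chi_k\,u_k\otimes\mathbf t_k$, where $(\chi_k)$ is a finitely supported real sequence. Let $y_k=r_k+\frac{1-\epsilon_k}2q_k$. For $k>m$ we have
\begin{equation}\label{eq:y}
y_k=-\big(p_k+\tfrac{1+\epsilon_k}2q_k\big)=\tfrac12(d_k-\epsilon_kq_k).
\end{equation}
In $I_k$, we decompose $\mathbf t_k$ in the two ways above. The two remainders contribute $\frac14\mu_k\chi_k^2(a_k\theta_k-b_k\theta_{k-1})\|q_k\|^2$, which is nonnegative by \eqref{eq:ab}. Hence, for $k>m$,
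\begin{equation}\label{eq:Ik}
\begin{aligned}
I_k\ge{}&a_k\mu_{k+1}\big\|\chi_{k+1}y_k-\tfrac{1-\epsilon_k}2(\chi_{k+1}-\chi_k)q_k\big\|^2\\
&-b_k\mu_{k-1}\big\|\chi_{k-1}y_k-\tfrac{1+\epsilon_k}2(\chi_k-\chi_{k-1})q_k\big\|^2+c\,\mu_k\chi_k^2\|q_k\|^2 .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:bulk}
I_k\ge4\|y_k\|^2+c\|q_k\|^2\qquad\text{if }k>m\text{ and }\chi_{k-1}=\chi_k=\chi_{k+1}=1 .
\end{equation}
If $\chi_m=\chi_{m+1}=1$, the two lowest terms satisfy
\begin{equation}\label{eq:low}
I_{m-1}=a_{m-1}\|r_{m-1}\|^2,\qquad
I_m\ge a_m\mu_{m+1}\|y_m\|^2+\tfrac14(a_m\theta_m-b_m)\|q_m\|^2 .
\end{equation}

Finally, suppose that $\chi_k=\chi(k/N)$ for $N-1\le k\le2N$, where $\chi$ is a fixed smooth function and $N$ is large. Expand \eqref{eq:Ik}. Each coefficient is a difference of two products of the same form. In this range $a_k-b_k=O(1)$, $\epsilon_k=O(N^{-1})$ and $\mu_{k+1}/\mu_{k-1}=1+O(N^{-1})$. Also, the first and second differences of $\chi_k$ are $O(N^{-1})$ and $O(N^{-2})$. So for $N\le k<2N$,
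\begin{equation}\label{eq:cut}
I_k\ge A_k\|y_k\|^2-CN^{2s}\big(N^{-1}\|y_k\|\,\|q_k\|+N^{-2}\|q_k\|^2\big),
\end{equation}
where $A_k=a_k\mu_{k+1}\chi_{k+1}^2-b_k\mu_{k-1}\chi_{k-1}^2=O(N^{2s})$. Moreover $A_k\ge0$ if $\chi$ is nonnegative and nondecreasing.

\subsection{Tensor tomography}

We can now prove Theorem \ref{thm:B}.

\begin{proof}
The case $m=0$ follows from the case $m=1$, so we assume $m\ge1$. Let $s_1=0$, and let $s_m=\ell_m-1=m-2+\frac n2$ for $m\ge2$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,\frac54]$ and to $1$ on $[\frac74,\infty)$.

\emph{Step 1: decay.} We claim that
\begin{equation}\label{eq:decay}
\sum_{k\ge1}k^{2s_m}\big(\|d_k\|^2+k^{-2}\|q_k\|^2\big)<\infty .
\end{equation}
Take $s=0$ and $\chi_k=\chi(k/N)(1-\chi(k/N'))$, where $N=2^j$ is large and $N'\to\infty$. By \eqref{eq:cut} and \eqref{eq:apriori}, the errors from the range $N'\le k<2N'$ tend to $0$. Let $D_j$ and $Q_j$ be the sums of $\|d_k\|^2$ and $\|q_k\|^2$ over $2^j\le k<2^{j+1}$. Then \eqref{eq:bulk} and \eqref{eq:cut} give, for every $\varepsilon>0$,
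\[
D_{j+1}+c\,Q_{j+1}\le\varepsilon D_j+C_\varepsilon4^{-j}Q_j .
\]
If $c>0$, the sequence $D_j+cQ_j$ therefore decays faster than any geometric sequence. If $c=0$, then $\sum_j4^{j(s_m-1)}Q_j<\infty$, by \eqref{eq:extra} or because $m=1$. Choosing $\varepsilon<4^{-s_m}$ gives $\sum_j4^{js_m}D_j<\inf\!ty$. This proves \eqref{eq:decay}.

\emph{Step 2: vanishing of the $y_k$.} Take $s=s_m$ and $\chi_k=1-\chi(k/N)$. Then $a_m\theta_m\ge b_m$. For $m=1$ this holds because $b_1=0$. For $m\ge2$ it is \eqref{eq:ab}, since $\theta_m=\frac{\ell_m-1}{\ell_m+1}$. By \eqref{eq:y}, \eqref{eq:cut} and \eqref{eq:decay}, the errors from the range $N\le k<2N$ tend to $0$ as $N\to\infty$. So \eqref{eq:bulk} and \eqref{eq:low} give $r_{m-1}=0$ and $y_k=0$ for all $k\ge m$. In other words,
\begin{equation}\label{eq:rel}
r_{m-1}=0,\qquad r_k=-\tfrac{1-\epsilon_k}2q_k,\qquad p_{k+1}=-\tfrac{1+\epsilon_{k+1}}2q_{k+1}\qquad(k\ge m).
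\end{equation}

\emph{Step 3: vanishing of the $q_k$.} Let $x_k=\|q_k\|^2$. We apply Lemma \ref{lem:beurling} to $w=u_k$, $k\ge m$, and use \eqref{eq:rel}. This gives
\[
b_{k+1}(1+\epsilon_{k+1})^2x_{k+1}\ge(a_k-b_k)x_k+a_{k-1}(1-\epsilon_{k-1})^2x_{k-1},
\]
where the last term is absent for $k=m$. If some $x_k$ with $k\ge m$ is positive, then so are all the later ones.

Both $a_{k-1}$ and $b_{k+1}$ equal $2\ell_k+O(k^{-1})$, and $a_k-b_k=4+O(k^{-2})$. So $\tilde x_k=k^{2s-1}x_k$ satisfies
\[
\tilde x_{k+1}\ge\big(1-\tfrac2k+O(k^{-2})\big)\tilde x_{k-1}+\big(\tfrac2k+O(k^{-2})\big)\tilde x_k .
\]
For large $k$, it follows that $\min(\tilde x_k,\tilde x_{k+1})\ge(1-Ck^{-2})\min(\tilde x_{k-1},\tilde x_k)$. Thus $\tilde x_k$ stays bounded away from $0$. This contradicts \eqref{eq:decay}, which implies $\sum\tilde x_k/k<\infty$. Hence $q_k=0$ for $k\ge m$. By \eqref{eq:rel}, we get $Xu_k=Yu_k=0$ for $k\ge m$.

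\emph{Step 4: conclusion.} Let $k\ge m$. Since $Fu_k=0$, \eqref{eq:pestov} and \eqref{eq:struct} give $\nhs u_k=0$, that is, $\nh u_k=\Omega^0\nv u_k$. The two sides have opposite parities in $v$, so both vanish. As $Xu_k=0$ too, the tensor $u_k$ is parallel.

Put $u''=\sum_{k\ge m}u_k$ and $u'=u-u''$. Then $Fu'=Fu$ is smooth. Ellipticity of $X_+$ shows in turn that $u_{m-1},\dots,u_0$ are smooth.

Suppose that $u_k\ne0$ for some $k\ge m$, and let $z=\nv u_k$. By \eqref{eq:struct} for the geodesic flow, $z$ is parallel along geodesics and $\mathcal R(z,v)v=0$. Also $z\ne0$ on a dense subset of every fiber. Lemma \ref{lem:energy}, with the two vectors exchanged, gives $\Omega v=0$ on that subset. So $\Omega=0$. By compactness, every geodesic carries a nonzero parallel normal Jacobi field, and the rank is at least two.
\end{proof}

\section{Liv\v{s}ic theory}\label{sec:livsic}

We now assume finite type. We fix $T$ and $\alpha$ as in its definition, and write $\kappa=\kappa_T$. In the exceptional case of Corollary \ref{cor:erg} we would have $\kappa\equiv0$, so the flow is ergodic.

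\subsection{Subellipticity}

Let $\pi_*$ denote averaging over the fibers of $SM\to M$.

\begin{lem}\label{lem:sub}
There is $\delta\in(0,1)$ with the following property. Let $B\in\Psi^1$ and $\chi\in C_c^\infty(\{\kappa>0\})$. If $\E(\psi)+\|\psi\|^2\le1$, then
\[
\|\psi\|_\delta\le C,\qquad\|\pi_*B\psi\|\le C_B,\qquad\|\chi B\psi\|\le C_{B,\chi}.
\]
\end{lem}

\begin{proof}
We may take $\psi$ smooth. The quadratic form $e+|\eta|^2$ is positive definite. By Lemma \ref{lem:index} and \eqref{eq:dual}, we have $e\ge C^{-1}\kappa|\eta|^2$. Hence
\begin{equation}\label{eq:elow}
e\ge C^{-1}\kappa\,|\zeta|^2 .
\end{equation}
This bounds $\|\chi\psi\|_1$, and the third estimate follows.

By ellipticity, $B=\nv^*\nv B'+B'E+B''$ with $B'\in\Psi^{-1}$ and $B''\in\Psi^0$. We have $\pi_*\nv^*=0$, and $\|E\psi\|_{-1}\le C\E(\psi)^{1/2}$ by the Cauchy--Schwarz inequality. This gives the second estimate.

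For the first, let $0<\varepsilon<1$ and $\chi_\varepsilon=\min(1,\kappa/\varepsilon)$. Since $\kappa$ is Lipschitz, \eqref{eq:elow} gives $\|\chi_\varepsilon\psi\|_1\le C/\varepsilon$. The set $O=\{\kappa<\varepsilon\}$ has volume at most $C\varepsilon^\alpha$.

Every vector field on $M$ lifts to a smooth combination of $F$ and the components of $\nhs$. So for smooth $\phi$,
\[
\big\|\pi_*|\phi|^2\big\|_{W^{1,1}(M)}\le C\big(\|\nhs\phi\|^2+\|F\phi\|^2+\|\phi\|^2\big).
\]
By the embedding $W^{1,1}\subset L^{n/(n-1)}$, the right side multiplied by $C\varepsilon^{\alpha/n}$ bounds $\|1_O\phi\|^2$. We apply this to $\phi=U_t\psi$ and average over $0\le t\le t_0$, where $t_0\le T$. As $\|U_t\psi-\psi\|\le t$, we get
\[
\|1_O\psi\|^2\le C\big(\varepsilon^{\alpha/n}t_0^{-1}+t_0^2\big).
\]
With $t_0=T\varepsilon^{\alpha/3n}$, this gives $\|(1-\chi_\varepsilon)\psi\|\le C\varepsilon^{\alpha/3n}$. Real interpolation between $L^2$ and $H^1$ bounds $\|\psi\|_\delta$ for every $\delta<\alpha/(\alpha+3n)$.
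\end{proof}

As in \cite{KN65}, subellipticity lets us absorb the error term of the energy estimate. Take $\beta=\delta$ in Proposition \ref{pps:energy}. Lemma \ref{lem:sub} then bounds $\|L_Nw\|_{\delta/2}^2$ by the right side of that estimate. By interpolation,
\[
\|L_Nw\|\le\varepsilon\|L_Nw\|_{\delta/2}+C_\varepsilon\|w\|_{-1},
\]
uniformly in $N$. Therefore, for each $\sigma\ge0$, there are $C_\sigma$ and $r$ such that
\begin{equation}\label{eq:final}
\|L_Nw\|^2+\E(\Lambda^{-\delta/2}L_Nw)\le C_\sigma\big(\|w\|_{-1}^2+N^\sigma\|V\|_{C^r}\|w\|^2+\|(F-iV)w\|_r^2\big).
\end{equation}

\subsection{Measurable solutions}

\begin{pps}\label{pps:meas}
If $f$ is smooth, every measurable solution of $Fu=f$ agrees almost everywhere with a smooth function.
\end{pps}

\begin{proof}
We may take $f$ and $u$ real. For $s>0$, let $c_s=\int e^{isu}$ and $w=e^{isu}-c_s$. Then $w\in L^2$ and
\[
(F-isf)w=isc_sf .
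\]
Put
\[
\epsilon=\|w\|^2=1-|c_s|^2,\qquad\varsigma=s+\|w\|_{-1},\qquad\Theta=\varsigma^2+s\epsilon .
\]
By dominated convergence, $c_s\to1$ and these three quantities tend to $0$ as $s\to0$.

We first show that $s\epsilon=o(\varsigma^2)$. Apply \eqref{eq:final} with $\sigma=0$ and $V=sf$. It shows that $\psi=\Lambda^{-(1+\delta)/2}w$ satisfies $\E(\psi)+\|\psi\|^2\le C\Theta$. By Lemma \ref{lem:sub},
\[
\|\pi_*w\|^2\le C\Theta,\qquad\|\chi w\|^2\le C_\chi\Theta\quad\text{for }\chi\in C_c^\infty(\{\kappa>0\}).
\]
Since $|w+c_s|=1$, we have $|w|^2=\epsilon-2\Rea(\bar c_sw)$. So the $L^2$ norm of $\pi_*|w|^2$ is at most $\epsilon+C\Theta^{1/2}$, and
\[
\epsilon=\int_M\pi_*|w|^2\le C_\chi\Theta+\|1-\chi^2\|\,\big(\epsilon+C\Theta^{1/2}\big).
\]
The open set $\{\kappa>0\}$ has full measure, so $\|1-\chi^2\|$ can be made arbitrarily small. Hence $\epsilon=o(\Theta^{1/2})$. As $s\le\Theta^{1/2}$, we get $s\epsilon=o(\Theta)$, and thus $s\epsilon=o(\varsigma^2)$.

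Now \eqref{eq:final} gives, for every $\sigma$ and $N$,
\[
\limsup_{s\to0}\|L_Nw/\varsigma\|^2\le C_\sigma',
\]
with $C'_\sigma$ independent of $N$. For $\sigma=0$, this bounds $w/\varsigma$ in $H^{-1/2}$. Along a subsequence, $w/\varsigma\to w_0$ in $H^{-1}$ and $s/\varsigma\to t_0\in[0,1]$. We then have $\|L_Nw_0\|^2\le C'_\sigma$ for all $N$. So $w_0\in H^{(\sigma-1)/2}$ for all $\sigma$, and $w_0$ is smooth. Passing to the limit, we also find
\[
Fw_0=it_0f,\qquad\int w_0=0,\qquad t_0+\|w_0\|_{-1}=1 .
\]
If $t_0=0$, then $w_0$ is a nonconstant first integral, which contradicts ergodicity. So $w_0/(it_0)$ is a smooth solution. By ergodicity again, it differs from $u$ by a constant.
\end{proof}

\subsection{Closed orbits}

The next lemma is the usual argument with a monotone quadratic form; compare \cite{Woj00}.

\begin{lem}
The Lyapunov exponents of the Liouville measure on $TSM/\R F$ are nonzero.
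\end{lem}

\begin{proof}
Let $J\ne0$ be a Jacobi field along $\gamma$, and let $W=\ip{J}{\nt J}$. Then $W'=|\nt J|^2-\ip{\M J}{J}\ge0$. The proof of \eqref{eq:elow} gives
\[
W(t+T)-W(t)\ge C^{-1}\kappa(\gamma(t))\big(|J(t)|^2+|\nt J(t)|^2\big)\ge C^{-1}\kappa(\gamma(t))\,|W(t)| .
\]
For almost every orbit we have $\kappa(\gamma(0))>0$, so $W(T)>0$ or $W(0)<0$. By Birkhoff's theorem for $\varphi_{\pm T}$, the function $|W|$ then grows exponentially in forward or in backward time. Hence no Oseledets vector has exponent $0$.
\end{proof}

We use Katok's closing lemma \cite{Kat80,KM95}, in its version for flows (see \cite{LY12}). It applies to an ergodic measure of a smooth flow without fixed points whose transverse exponents are nonzero. It provides $\lambda>0$ and an increasing sequence of compact sets $\Gamma_j$, whose union has full measure, with the following property.

Given $j$ and $\varepsilon>0$, there are $\delta_0,T_0>0$ such that the following holds. Suppose that $z$ and $\varphi_Lz$ lie in $\Gamma_j$, with $L\ge T_0$ and $d(z,\varphi_Lz)<\delta_0$. Then there are a point $z'$ of some period $L'$, and a reparametrization $\vartheta:[0,L]\to[0,L']$, such that
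\[
d(\varphi_{\vartheta(t)}z',\varphi_tz)+|\vartheta'(t)-1|\le\varepsilon\,e^{-\lambda\min(t,L-t)} .
\]
The exponential factor reflects the fact that both orbits stay in the same Lyapunov charts, where the section maps are uniformly hyperbolic.

We can now prove Theorem \ref{thm:A}.

\begin{proof}
Let $f$ be smooth with $I^\Omega f=0$. We construct a measurable solution as in \cite{KM95}. In the situation of the closing lemma, the integral of $f$ over the orbit of $z'$ vanishes, so
\begin{equation}\label{eq:closing}
\Big|\int_0^Lf(\varphi_tz)\,dt\Big|\le C\varepsilon\|f\|_{C^1}.
\end{equation}
By ergodicity, we can choose $z_0$ with the following property. For every $j$ and every rational $t$, almost every point of $\Gamma_j\cap\varphi_{-t}\Gamma_j$ is a limit of points $\varphi_{t_i}z_0$ of this set, with $t_i\to\infty$.

Whenever $\varphi_{t_i}z_0\in\Gamma_j$ tends to $z$ with $t_i\to\infty$, set
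\[
u(z)=\lim_{i\to\infty}\int_0^{t_i}f(\varphi_tz_0)\,dt .
\]
By \eqref{eq:closing}, the limit exists and depends neither on the sequence nor on $j$. It is continuous on the closed set of such points $z\in\Gamma_j$. So $u$ is measurable and defined almost everywhere. By construction, $u\circ\varphi_t-u=\int_0^tf\circ\varphi_{t'}\,dt'$ almost everywhere for rational $t$. The same holds for every $t$, by continuity in measure.

Proposition \ref{pps:meas} now gives (1). If moreover $f$ has degree $\le m$, the smooth solution $u$ satisfies \eqref{eq:extra}. Theorem \ref{thm:B} then shows that $u$ has degree $\le\max(m-1,0)$, which is (2).
\end{proof}

\appendix

\section{Two examples}\label{app}

\subsection{Horocycle flows}

Let $M$ be an oriented hyperbolic surface and let $\Omega$ be its area form. Then $\M=0$, and $F=\eta_++\eta_-+\partial_\theta$ generates the horocycle flow. Here $\eta_\pm$ are the Guillemin--Kazhdan operators. On the $k$-th Fourier mode they satisfy $[\eta_+,\eta_-]=k/2$ and $\eta_+^*=-\eta_-$. Solutions of finite regularity for this flow are described in \cite{FF03}; here is an explicit one.

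Let $m\ge2$, and let $u_m\ne0$ be a holomorphic $m$-differential, so that $\eta_-u_m=0$. For $k\ge m$, define
\[
u_{k+1}=\frac{2i}{k+m}\,\eta_+u_k .
\]
By induction, $\eta_-\eta_+u_k=-\frac14(k+m)(k-m+1)u_k$. It follows that
\[
\eta_-u_{k+1}=-\tfrac i2(k-m+1)u_k,\qquad\eta_+u_k=-\tfrac i2(k+m)u_{k+1},\qquad
\|u_{k+1}\|^2=\frac{k-m+1}{k+m}\|u_k\|^2 .
\]
So $\|u_k\|^2$ is comparable to $k^{1-2m}$. The function $u=\sum_{k\ge m}u_k$ lies in $L^2$ and solves $Fu=i(m-\frac12)u_m$. It has infinite degree, although $\sum k^{t}\|u_k\|^2<\infty$ for every $t<2m-2$. Thus the exponent in \eqref{eq:extra} is optimal for $n=2$.

\subsection{Flat cylinders}

Let $\Omega=0$, and let $M$ be a nonpositively curved surface containing a flat cylinder $S^1\times(-1,1)$, with height coordinate $y$. For $0\ne\phi\in C_c^\infty(-1,1)$, set $u=\phi(y)/dy(v)$. This is a measurable solution of $Fu=\phi'(y)$, whose right side has degree $0$. The function $u$ lies in $L^p$ for every $p<1$, but it is neither smooth nor of finite degree. So finite type cannot be dropped from Proposition \ref{pps:meas}, and $L^2$ cannot be replaced by $L^p$ with $p<1$ in Theorem \ref{thm:B}.

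\end{document}
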